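\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\x}{{\bf x}}
\newcommand{\qed}{\ \ \rule{1ex}{1ex}\bigskip}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}~~}
\newcommand{\pf}{\medskip\noindent{\bf Proof}: }

\begin{document}
\title{The inverse wave trace problem for convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We prove that a generic convex surface is not determined, even locally, by its wave invariants. Uncountably many nearby metrics, no two isometric, have the same eigenvalues to infinite order.
\end{abstract}

\section{Introduction}

The wave invariants of a metric $g$ are the coefficients of the singularities of $\Tr e^{it\sqrt{\Delta_g}}$. Zelditch [Z.1] showed that they determine a simple analytic surface of revolution within its class, and he offered the proof as a model for more general inverse results. We ask what becomes of this method when there is no symmetry. The closed geodesics of a generic metric on $S^2$ are dense in phase space, and each contributes infinitely many invariants to the trace. One might hope that together they determine the metric, at least locally.

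They do not. Let ${\cal K}$ be the space of smooth metrics of positive curvature on $S^2$, with the $C^\infty$ topology, and let $0=\lambda_0(g)<\lambda_1(g)\le\dots$ be the eigenvalues of $\Delta_g$.

\head{Theorem I}{\it There is a residual set ${\cal K}^*\subset{\cal K}$ with the following property. Let $g\in{\cal K}^*$ and $N\ge1$. Then every neighborhood of $g$ contains a Cantor set of pairwise non-isometric metrics $h$ such that:

\noindent (a) $\Delta_h-U\Delta_gU^*$ is a smoothing operator, for some unitary Fourier integral operator $U$ associated to a homogeneous canonical transformation;

\noindent (b) $\lambda_n(h)-\lambda_n(g)=O(n^{-m})$ for every $m$;

\noindent (c) $h$ and $g$ have the same first $N$ eigenvalues and the same first $N$ heat coefficients.}

\head{Corollary}{\it For these metrics, $\Tr e^{it\sqrt{\Delta_h}}-\Tr e^{it\sqrt{\Delta_g}}\in C^\infty(\R)$. Thus the wave invariants do not determine a generic metric in ${\cal K}$, even locally and up to a countable ambiguity.}
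\bigskip

We do not prove that $h$ is exactly isospectral to $g$. Nor do we settle the question of [Z.1] whether a metric isospectral to a surface of revolution must be one. The Theorem shows that, for a generic convex surface, any proof of spectral determination must use information lying beyond all orders of the high frequency asymptotics.

Two generic conditions drive the proof. Given a unit vector $v$, let $\gamma$ be its geodesic, $K$ the curvature along $\gamma$, and $K_\nu$ the normal derivative of the curvature. Let $J''+KJ=0$, $J(0)=0$, $J'(0)=1$. Since $K>0$, the zeros $0=t_0<t_1<\dots$ of $J$ form an infinite sequence. Put
$$\beta_i(v)=\int_0^{t_i}K_\nu J^3\,dt.$$

\head{(0.1) Definition}{\it A metric in ${\cal K}$ is $k$-regular if:

\noindent (i) every $C^1$ first integral of its geodesic flow on the unit bundle is constant;

\noindent (ii) for every $v$, the sequence $\beta_i(v)$ takes at least $k+1$ distinct values.

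\noindent It is regular if it is $k$-regular for every $k$.}
\bigskip

In optical terms, $\beta_i$ is the cubic aberration with which a point source is focused at its $i$th conjugate point. On the round sphere all the $\beta_i$ vanish.

The closest earlier examples known to us are the Penrose--Lifshits mushrooms. These are special pairs of non-convex plane domains with equal wave invariants; see [Z.2], [F.K], and [B.K] for a related construction. In the positive direction, the wave invariants of a non-degenerate elliptic closed geodesic determine its quantum Birkhoff normal form [G.1], and in negative curvature the lengths alone exclude isospectral deformations [G.K]. The sphere is known to be flexible at the classical level: there are the Zoll metrics [G.2], the surfaces of revolution with conjugate geodesic flows [Z.1], [A.M], and the recent constructions of nearly round metrics with prescribed return maps or positive entropy [R], [L.L.U.Z]. In [Z.1], however, the first quantum correction to the normal form already removes the classical ambiguity. Our concern is with all the quantum corrections.

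The mechanism is as follows. A rapidly oscillating perturbation of the metric can be cancelled, to leading order, by another one at a conjugate point. For the X-ray transform this is due to Monard--Stefanov--Uhlmann [M.S.U], and the effect of unequal weights at the conjugate points is studied in [H.M.S]. We observe that a perturbation placed at the $i$th conjugate point enters the $j$th quantum correction with weight $\beta_i^j$. With $k+1$ conjugate points we can therefore prescribe $k+1$ terms of the symbol, by inverting a Vandermonde matrix. A Newton scheme in the manner of Moser [Mo] then gives the following, which is stated precisely in \S4.

\head{Main Lemma}{\it Let $g$ be $k$-regular, with $k$ large. Every real, even symbol with terms of degrees $2,0,\dots,2-2k$ which is close to that of $\Delta_g$ is conjugate, up to $k$ constants, to the symbol of a nearby Laplacian. The last term need only be close in $H^{-3}$.}
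\bigskip

The weak norm is essential. By (0.1)(i), any error of mean zero in the last term can be made small in $H^{-3}$ by a conjugation. This yields:

\head{Final Lemma}{\it Let $k$ be large. Suppose that the symbols of $\Delta_g$ and $\Delta_h$ are conjugate to order $k$ and that $h$ is $(k+1)$-regular. Then an arbitrarily $C^{2k}$-small change of $h$ makes them conjugate to order $k+1$.}
\bigskip

The Theorem follows from the two lemmas by a category argument.

Some problems remain. Can the rapidly decreasing error in (b) be removed for suitable $g$? Can the Cantor set be replaced by an arc? What happens if both metrics are analytic, or if $g$ is integrable, so that (0.1)(i) fails?

\section{Classical dynamics}

We write $g_q=q^{-2}g_{can}$ for a positive function $q\in C^\infty(S^2)$. By uniformization [E.E], $(\psi,q)\mapsto\psi^*g_q$ is a homeomorphism onto the space of metrics, where $\psi$ runs over the orientation preserving diffeomorphisms fixing three points. So an isometry invariant property is generic among metrics if and only if it is generic among conformal factors. From now on we identify $q$ with $g_q$ and regard ${\cal K}$ as an open subset of $C^\infty(S^2)$.

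\subsection{First integrals}

\head{(1.1.1) Proposition}{\it A generic metric satisfies (0.1)(i).}

\pf For a generic metric, all closed geodesics and their iterates are non-degenerate [An]. Also generically, there are closed geodesics $\gamma_1,\gamma_2,\dots$ such that normalized arclength on $\gamma_1+\dots+\gamma_n$ converges weakly to normalized area [L.S, Theorem 1.1].

Lift these measures to the unit bundle, using both orientations, and let $\mu$ be a weak limit. Let $w$ be the difference between $\mu$ and normalized Liouville measure, and expand $w=\sum w_n$ in Fourier series along the fibers. Then $w_0=0$ and the odd terms vanish. The geodesic vector field splits as $X=\eta_++\eta_-$, where $\eta_\pm$ shifts $n$ by $\pm1$ [G.K]. So $Xw=0$ reads $\eta_-w_{n+2}=-\eta_+w_n$. In degree $n>0$ the kernel of $\eta_-$ consists of the holomorphic $n$-differentials, and on $S^2$ these vanish. Since $w$ is real, induction gives $w=0$.

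Hence the periodic orbits are dense in the unit bundle (see also [C]). The differential of a first integral vanishes along every non-degenerate periodic orbit, and so vanishes identically.\qed

\subsection{Aberration at conjugate points}

\head{(1.2.1) Proposition}{\it For each $k$, condition (0.1)(ii) is open in the $C^4$ topology and generic in ${\cal K}$. Hence regular metrics are residual.}

\pf The zeros $t_i$ are simple, so $t_i$ and $\beta_i$ depend continuously on $v$ and on $q\in C^4$, and smoothly on smooth parameters. Openness follows by compactness.

In Fermi coordinates $(t,y)$ along a short arc of $\gamma$, multiply $q$ by $e^{\kappa(t)y^3}$, suitably cut off. This changes neither the arc nor $K$ along it, and it adds $6\kappa$ to $K_\nu$. A compact piece of the image of $\gamma$ has finitely many self-crossings, and we use arcs which avoid them. In this way
$$\delta(\beta_i-\beta_{i-1})=6\int_{t_{i-1}}^{t_i}\kappa J^3\,dt,$$
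where $\kappa$ is periodic if $\gamma$ is closed.

Put $n=k+3$. If $\gamma$ is not closed, $q\mapsto(\beta_1,\dots,\beta_n)$ is therefore a submersion. The same holds if $\gamma$ has primitive length $\ell$ and the $t_i$ are distinct modulo $\ell$. Indeed, a non-trivial combination of the functions $1_{[t_{i-1},t_i]}J^3$, pushed forward to $\R/\ell\mathbb Z$, has a jump in its third derivative and so is not zero.

The vectors in $\R^n$ for which $0,\beta_1,\dots,\beta_n$ take at most $k$ values form finitely many subspaces of codimension $4$, while $v$ ranges over a $3$-manifold. The set of $(q,v)$ at which we have a submersion is open. Cover it by countably many closed product neighborhoods, near each of which a fixed finite dimensional space of variations suffices. By Sard's theorem, each one excludes only a closed nowhere dense set of $q$.

There remains the case where $\gamma$ is closed and two zeros of $J$ agree modulo $\ell$. Then $J$ is a real eigenvector of a power of the linear Poincar\'e map. If all iterates are non-degenerate, this forces $J(t+\ell)=\mu J(t)$ with $\mu$ real and $|\mu|\neq1$. At the zeros $t=p\ell$ the values of $\beta$ are
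$$I(1+\mu^3+\dots+\mu^{3(p-1)}),\qquad I=\int_0^\ell K_\nu J^3\,dt.$$
These are distinct if $I\ne0$. A hyperbolic closed geodesic carries finitely many such $v$. It persists under small perturbations, and by the variation above the condition $I\neq0$ is open and dense among them. Countably many conditions of this kind cover all cases.\qed

\section{Quantum dynamics}

\subsection{Symbols}

We use the geodesic Weyl quantization of the round sphere (cf.\ [D.L.S]). The kernel of $\Op(a)$ at the pair $(\exp_x(v/2),\exp_x(-v/2))$ is $(2\pi)^{-2}\int e^{i\xi\cdot v}a(x,\xi)\,d\xi$, multiplied by a cutoff in $|v|$. This quantization commutes with $SO(3)$, and $\Op(a)^*=\Op(\bar a)$. The complex conjugate of $\Op(a)$ is $\Op(\bar a\circ\sigma)$, where $\sigma(x,\xi)=(x,-\xi)$.

\head{(2.1.1) Proposition}{\it The symbol of $\Op(a)\Op(b)$ has an expansion $\sum i^nB_n(a,b)$. Each $B_n$ is a real invariant bidifferential operator which lowers homogeneity by $n$ and has order at most $n$ in each argument. Interchanging the arguments, or conjugating by $\sigma$, multiplies $B_n$ by $(-1)^n$.}

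\pf The symbol at $z=(x,\xi)$ is an oscillatory integral of $a(z_1)b(z_2)$ with real amplitude and phase $\xi_1\cdot v_1+\xi_2\cdot v_2-\xi\cdot v$. Here $v_1,v_2,v$ are the sides of the geodesic triangle with midpoints $x_1,x_2,x$. The phase has a non-degenerate critical point at $z_1=z_2=z$, and it vanishes identically when $z_1=z$ or $z_2=z$. So its Hessian pairs $z_1$ with $z_2$, and every higher Taylor monomial contains both variables.

A term of the stationary phase expansion with $e$ factors of the inverse Hessian and $p$ higher monomials has order $n=e-p$. Each monomial absorbs at least one of the $e$ derivatives in $z_1$, so at most $n$ fall on $a$. The same holds for $b$. The symmetries follow from those of $\Op$.\qed

Let ${\cal S}_k^+$ be the space of sums $a=a_0+\dots+a_k$, where $a_j$ is smooth on $T^*S^2\setminus0$, real, even under $\sigma$, and homogeneous of degree $2-2j$. Define ${\cal S}_k^-$ in the same way with odd terms of degree $1-2j$. We allow $k=\infty$. For $u\in{\cal S}_k^-$ and $a\in{\cal S}_k^+$, let $[u,a]\in{\cal S}_k^+$ be the truncated symbol of $i[\Op(u),\Op(a)]$. By (2.1.1),
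$$[u,a]_j=\sum_{i+l+r=j}C_r(u_i,a_l),\leqno(2.1.2)$$
where $C_0$ is the Poisson bracket and $C_r$ has order at most $2r+1$ in each argument.

We identify the Laplacian of $g_q$ with the unitarily equivalent operator $\Delta_q=q\Delta_{can}q$ on the round sphere. Its symbol is
$$Q(q)=q^2|\xi|^2+V(q),$$
where $V(q)$ is a function on $S^2$ given by an invariant quadratic expression in the 2-jet of $q$. For $c\in\R^k$ put
$$Q(q,c)=Q(q)+\sum_{j=1}^kc_j|\xi|^{2-2j}\in{\cal S}^+_k.$$

Let $H=q^2|\xi|^2$ and $Y_q=\{H=1\}$. On homogeneous functions restricted to $Y_q$, the operator $C_0(\cdot,H)$ is a constant multiple of the geodesic vector field $X$. The operator $M=C_1(\cdot,H)$ has order three, and its principal symbol $m$ does not depend on the homogeneity.

Let $\zeta_t\ne0$ be a covector on $Y_q$ which annihilates $X$ and is transported by the geodesic flow. Its value $J(t)$ on the unit vertical vector is a non-trivial solution of the Jacobi equation. Thus $\zeta_t$ is pulled back from $S^2$ exactly when $J(t)=0$.

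\head{(2.1.3) Proposition}{\it If $J(t')=J(t'')=0$, then $\int_{t'}^{t''}m(\zeta_t)\,dt$ is a universal non-zero multiple of $\int_{t'}^{t''}K_\nu J^3\,dt$.}

\pf Pass to the ordinary Weyl quantization on half-densities in Fermi coordinates $(t,y)$ for $g_q$. The midpoint changes by $O(|v|^2)$ and the difference vector by $O(|v|^3)$. So symbols transform as $a\mapsto a+Da+\dots$, where $D$ lowers homogeneity by two, has order at most three, and has a fiber derivative in every term. To leading order $M$ changes by a multiple of $[X,D]$. The integral therefore changes by a multiple of the difference between the values of the third order symbol of $D$ at $\zeta_{t''}$ and $\zeta_{t'}$. Both values vanish, since these covectors come from the base.

In Fermi coordinates $H=\eta^2+\tau^2(1+Ky^2+\frac13K_\nu y^3+O(y^4))$, and $\zeta_t=J\,d\eta-J'dy$. By Moyal's formula the third order symbol is a non-zero constant times $(J\partial_y+J'\partial_\eta)^3H=2K_\nu J^3$.\qed

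\subsection{Conjugacy}

\head{(2.2.1) Definition}{\it A path is a continuous map $u:[0,1]\to{\cal S}_k^-$ which vanishes at the endpoints. It carries $a(0)$ to $a(1)$ if $\dot a=[u(t),a]$ in ${\cal S}^+_k$. We then say that $a(0)$ and $a(1)$ are conjugate to order $k$.}
\bigskip

The equation is a triangular system of transport equations, so it has a unique smooth solution, depending continuously on the data. Paths can be reversed and concatenated. The flow of $u_0$ is a homogeneous canonical transformation relating the principal symbols. In particular, conjugacy of $Q(q)$ and $Q(q')$ preserves (0.1)(i).

Let $\dot U=i\Op(u(t))U$, $U(0)=1$, where $u(t)$ is summed asymptotically if $k=\infty$. Then $U=U(1)$ is a unitary Fourier integral operator. Differentiating $U(t)^*\Op(a(t))U(t)$ and using Egorov's theorem, we get
$$U\Op(a(0))U^*-\Op(a(1))\in\Psi^{-2k}.\leqno(2.2.2)$$

\head{(2.2.3) Proposition}{\it If $Q(q)$ is conjugate to $Q(q',c)$ to order $k$, then $c=0$.}

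\pf Otherwise let $c_j$ be the first non-zero constant. Let $A,A'$ be $\Delta_q,\Delta_{q'}$ with the eigenvalue $0$ replaced by $1$. By (2.2.2), $UAU^*=A'+B$, where $B$ has principal symbol $c_j|\xi|^{2-2j}$. Hence
$$\Tr A^{-s}-\Tr A'^{-s}=-s\int_0^1\Tr B(A'+tB)^{-s-1}\,dt.$$
The first pole of the integral is at $s=1-j$, and its residue is a non-zero multiple of $c_j$. But the zeta function of a metric on $S^2$ is regular away from $s=1$, and by Gauss--Bonnet both traces on the left equal $\frac13$ at $s=0$. This is a contradiction for $j\geq2$ and for $j=1$.\qed

\subsection{Graded norms}

Fix a finite $k\ge2$ and put
$$s_0=2k+4.$$
Constants may depend on $k$. We restrict homogeneous symbols to the round unit bundle $SO(3)$. The {\it frequencies} of a function are the integers $n$ for which its Peter--Weyl component of spin $n$ is non-zero. The operators $C_r$ have constant coefficients in invariant vector fields. So from frequencies $n_1,n_2$ they produce only frequencies between $|n_1-n_2|$ and $n_1+n_2$.

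Let $\Pi_\Lambda$, $\Lambda=1,2,4,\dots$, be a smooth Littlewood--Paley partition, with $\Pi_\Lambda$ supported in frequencies $[\Lambda/2,2\Lambda]$ for $\Lambda>1$. On ${\cal S}^\pm_k$ put
$$|a|_\Lambda=\sum_j\Lambda^{-3j}\|a_j\|_{L^2},\qquad \|a\|_s=\sum_\Lambda\Lambda^s|\Pi_\Lambda a|_\Lambda.$$
Functions on $S^2$ are given the weight $j=0$, and vectors of constants have their Euclidean norm. Note that $\|q\|_{s_0}$ controls $\|q\|_{C^{2k+2}}$, whereas for large $k$ the last components of $a$ are measured in spaces of negative order.

\head{(2.3.1) Proposition}{\it For $s\ge s_0-2$,
$$\|[u,a]\|_s\le C_s\big(\|u\|_{s+1}\|a\|_{s_0-2}+\|u\|_{s_0-2}\|a\|_{s+1}\big).\leqno{\rm (a)}$$
The bilinear map associated to $Q(q)$ satisfies the same estimate with $s$ in place of $s+1$. If $\|u\|_{s_0+1}\le1$, $|t|\le1$ and $s\ge s_0$, then}
$$\|e^{t\ad u}a\|_s\le C_s\big(\|a\|_s+\|u\|_{s+1}\|a\|_{s_0}\big).\leqno{\rm (b)}$$

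\pf Suppose that the two arguments, in either order, have frequencies comparable to $\Lambda_1\le\Lambda_2$, and that their norms $|\cdot|_{\Lambda_1}$, $|\cdot|_{\Lambda_2}$ equal $1$. Apply $C_r$ to component $i$ of the first and component $l$ of the second. The result lies in component $j=i+l+r\le k$. By Bernstein's inequality its $L^2$ norm is at most
$$C\Lambda_1^{3i+2r+5/2}\Lambda_2^{3l+2r+1}.$$
If $\Lambda_1\ll\Lambda_2$, its frequencies are comparable to $\Lambda_2$, and its norm $\|\cdot\|_s$ is at most
$$C_s\Lambda_1^{r+5/2}\Lambda_2^{s+1}(\Lambda_1/\Lambda_2)^{3i+r}.\leqno(2.3.2)$$
If $\Lambda_1$ and $\Lambda_2$ are comparable, this norm is at most $C_s\Lambda_2^{\max(s,3j)+r+4}\le C_s\Lambda_2^{s+2k+2}$, because $s\ge2k+2$. Summation gives (a). The statement about $Q$ is the usual product estimate.

For (b), let $\dot a=[u,a]$. The interactions in which the frequency of $u$ is not much the smaller contribute at most $C_s\|u\|_{s+1}\|a\|_{s_0}$. Of the others, those with $i+r\geq1$ lose no derivative, by (2.3.2). What remains is the paraproduct part of the real first order operator $C_0(u_0,\cdot)$, acting on each $a_j$. Commute it with $\Pi_\Lambda$ and integrate by parts. Its contribution to $\frac d{dt}\|\Pi_\Lambda a_j\|_{L^2}$ is at most $C\|u_0\|_{C^2}\sum_{\Lambda'\sim\Lambda}\|\Pi_{\Lambda'}a_j\|_{L^2}$. Thus
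$$\Big|\frac d{dt}\|a\|_s\Big|\le C_s\big(\|u\|_{s_0}\|a\|_s+\|u\|_{s+1}\|a\|_{s_0}\big).$$
Now apply Gronwall's inequality, first with $s=s_0$.\qed

\section{The linearized equation}

Fix a $k$-regular metric $q_0$ and any $c^0\in\R^k$. The linearization of the conjugacy problem at $(q,c)$ is
$$L_{q,c}\,\x=dQ_{(q,c)}(\phi,\dot c)+[u,Q(q,c)],\qquad \x=(\phi,\dot c,u)\in C^\infty(S^2)\times\R^k\times{\cal S}_k^-.$$

\subsection{A single frequency}

\head{(3.1.1) Proposition}{\it Let $k$ exceed an absolute constant. There is a constant $C$ such that the following holds for $(q,c)$ near $(q_0,c^0)$ in $\|\cdot\|_{s_0}$ and for $\Lambda\geq C$. To each $e\in{\cal S}^+_k$ with frequencies in $[\Lambda/2,2\Lambda]$ one can assign, linearly, an $\x=(\phi,0,u)$ with frequencies in $[\Lambda/C,C\Lambda]$ such that}
$$|\x|_\Lambda\le C\Lambda^{1/2}|e|_\Lambda,\qquad |L_{q,c}\,\x-e|_\Lambda\le C\Lambda^{-1/2}|e|_\Lambda.$$

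\pf We use semiclassical calculus [Zw] with $\hbar=1/\Lambda$. Normalize $|e|_\Lambda=1$. All bounds $O(\cdot)$ refer to $L^2$.

\medskip\noindent{\it Step 1: Reduction to a model.} Restrict symbols to $Y_q$ and multiply their $j$th components by $\hbar^{3j}$. They become functions with values in $\mathbb C^{k+1}$. Let ${\bf e}_0,\dots,{\bf e}_k$ be the standard basis, and let $S{\bf e}_j={\bf e}_{j+1}$, $S{\bf e}_k=0$.

The part of $u\mapsto[u,Q(q,c)]$ which raises the component by $r$ has order at most $2r+1$. Its coefficients contain at most $2r+1$ derivatives of $q$, so they are uniformly bounded. On frequencies $O(\Lambda)$ it therefore has norm $O(\hbar^{3r-2r-1})$, which is $O(\hbar)$ for $r\ge2$. The lower order terms with $r=1$, and the map $\phi\mapsto dV(\phi)$, are also $O(\hbar)$. After multiplying $u$ and $M$ by constants, we conclude that up to an operator of norm $O(\hbar)$, $L_{q,c}\,\x$ equals
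$${\cal D}u+(\pi^*f)\,{\bf e}_0,\qquad {\cal D}=X+\hbar^3SM,\qquad f=2\phi/q.$$
Here $\pi:Y_q\to S^2$ is the projection.

It suffices to find complex $u,f=O(\hbar^{-1/2})$, microlocalized in fixed compact sets of non-zero covectors, such that
$${\cal D}u+(\pi^*f)\,{\bf e}_0=e+O(\hbar^{1/2})\quad\mbox{modulo functions odd under }\sigma.\leqno(3.1.2)$$
For we can then take real parts, replace $u$ by its odd part, and truncate $u$ and $\phi$ to frequencies in $[\Lambda/C,C\Lambda]$. The truncation changes them by $O(\hbar^2)$ in the semiclassical $H^3$ norm, which does not affect (3.1.2).

By a finite microlocal partition of unity, we may assume that $e$ is microlocalized as near as we wish to one non-zero covector. If this covector does not annihilate $X$, then $\hbar{\cal D}$ is elliptic there. In that case we take $f=0$ and get $u=O(\hbar)$, with error $O(\hbar)$. So suppose that it annihilates $X$.

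\medskip\noindent{\it Step 2: Transport to a transversal.} Let $J$ be the Jacobi field of the covector. It is a multiple of the field in (0.1) started at any of its zeros. By (0.1)(ii) and (2.1.3), $J$ has zeros $t^0,\dots,t^k$ at which $\int_0^tm(\zeta_{t'})\,dt'$ takes distinct values.

Choose a flow box $(t,z)\in(-T,T)\times\Omega$, with $\Omega$ a disc, which contains these times and in which $X=\partial_t$. It may be only immersed in $Y_q$. This is harmless, since compactly supported functions can be pushed forward by summing over preimages, and this commutes with ${\cal D}$. Write $(\tau,\zeta)$ for the dual variables. The transported covector is $(t,z_0;0,\zeta_0)$.

The principal symbol of $\hbar^3M$ is $-im$, with $m$ real. Let $m_0(t,z,\zeta)$ be $m(t,z,0,\zeta)$, cut off outside a neighborhood of $(z_0,\zeta_0)$. Let $W(t)$ solve $\partial_tW=iS\Op_\hbar(m_0)W$, $W(0)=1$, on $\Omega$. Since $S$ is nilpotent, $W$ and $W^{-1}$ are finite Dyson series. The principal symbol of $W(t)^{-1}$ is
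$$e^{-iSb(t,z,\zeta)},\qquad b(t,z,\zeta)=\int_0^tm_0(t',z,\zeta)\,dt'.$$

Suppose that $F=O(\hbar^{-1/2})$ is compactly supported in the box and microlocalized near the transported covector, and that
$$\int W(t)^{-1}F(t)\,dt=O(\hbar^{1/2}).\leqno(3.1.3)$$
Put $u(t)=W(t)\int_{-T}^tW^{-1}F$, and cut $u$ off near $t=T$ and near $\partial\Omega$. By (3.1.3) the cutoff costs $O(\hbar^{1/2})$. Both $u$ and $\partial_tu$ are $O(\hbar^{-1/2})$, and $u$ is again microlocalized near the transported covector. There $m-m_0$ is divisible by $\tau$, so this difference contributes $O(\hbar\|\partial_tu\|+\hbar\|u\|)$. Hence
$${\cal D}u=F+O(\hbar^{1/2}).$$

\medskip\noindent{\it Step 3: Sources at the conjugate points.} At time $t^i$ the transported covector is $\pi^*\eta_i$, where $\eta_i\ne0$ is conormal to the geodesic at a point $x_i\in S^2$. Let $\chi_i$ be a cutoff of small support, equal to $1$ near $(t^i,z_0)$, and put
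$$R_if(z)=\int\chi_i(t,z)f(\pi(t,z))\,dt.$$
This is a local X-ray transform without conjugate points. It is a Fourier integral operator of order $-\frac12$, elliptic at $(x_i,\eta_i)$ (see [M.S.U]). Its canonical relation consists of the $(z,\zeta;x,\eta)$ such that $x=\pi(t,z)$ and $\pi^*\eta=(0,\zeta)$ for some $t$. This relation is locally a graph. Indeed $(x,\eta)$ determines the geodesic, while $(z,\zeta)$ determines the time $t=t^i(z,\zeta)$ as a simple zero of a Jacobi field.

So for any scalar $a_i=O(1)$ microlocalized near $(z_0,\zeta_0)$ there is an $f_i=O(\hbar^{-1/2})$, microlocalized near $(x_i,\eta_i)$, with $R_if_i=a_i+O(\hbar)$. Inserting $W(t)^{-1}$ in the integral multiplies the principal symbol of $R_i$ by the symbol of $W(t)^{-1}$ on the canonical relation. Thus, with $b_i(z,\zeta)=b(t^i(z,\zeta),z,\zeta)$,
$$\int W(t)^{-1}\chi_i(\pi^*f_i)\,{\bf e}_0\,dt=\Op_\hbar(e^{-iSb_i}{\bf e}_0)\,a_i+O(\hbar^{1/2}).$$
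The $j$th entry of $e^{-iSb_i}{\bf e}_0$ is a non-zero constant, depending only on $j$, times $b_i^j$. Near $(z_0,\zeta_0)$ the numbers $b_0,\dots,b_k$ are distinct. By Vandermonde's determinant these $k+1$ columns form an elliptic matrix symbol. We can therefore choose the $a_i$ so that
$$F=e-\sum_i\chi_i(\pi^*f_i)\,{\bf e}_0$$
satisfies (3.1.3).

Put $f=\frac12\sum f_i$. Modulo odd functions,
$$\pi^*f=\sum_i\chi_i\pi^*f_i+\frac12\sum_i(1-\chi_i-\chi_i\circ\sigma)\pi^*f_i.$$
Over $x_i$, the covector $\pi^*\eta_i$ annihilates $X$ only at the two unit vectors tangent to the geodesic. So if the microsupport of $e$ is small enough, the last sum is microlocalized where $\hbar{\cal D}$ is elliptic. It is removed as in Step 1, with error $O(\hbar^{1/2})$. Together with Step 2 this proves (3.1.2).

\medskip\noindent{\it Step 4: Uniformity.} The same partition and cutoffs serve for all $q$ near $q_0$. Apart from the bounds in Step 1, we have used only $L^2$ boundedness, the leading term of the composition formulae, and pseudolocality to a fixed order in $\hbar$. The value of $k$ affects how often these are used, but not how many derivatives they require. So the constants are uniform on a $C^{r_0}$ neighborhood of $q_0$, for an absolute $r_0$. It is enough to take $2k\ge r_0$.\qed

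\subsection{A tame right inverse}

We carry along finitely many side conditions. Let $\Phi$ be a smooth map to $\R^d$ defined on a $C^r$ neighborhood of $q_0$, with $r\le k$. Call $\Phi$ {\it admissible} at $q_0$ if the components of $d\Phi_{q_0}$ are smooth densities which, together with the differential of the area, are linearly independent. Put $\hat L_{q,c}\,\x=(L_{q,c}\,\x,\,d\Phi_q\phi)$.

\head{(3.2.1) Proposition}{\it Let $\Phi$ be admissible at $q_0$. For $(q,c)$ near $(q_0,c^0)$ in $\|\cdot\|_{s_0+1}$, the operator $\hat L_{q,c}$ has a right inverse ${\cal E}$ with}
$$\|{\cal E}\hat e\|_{s-1}\le C_s\big(\|\hat e\|_s+\|q\|_{s+1}\|\hat e\|_{s_0}\big),\qquad s\ge s_0.$$

\pf {\it High frequencies.} Let $e$ be as in (3.1.1), with $\Lambda$ large. Let $q^\flat$ be the truncation of $q$ to frequencies below $\Lambda/8C$, and let $\x$ be given by (3.1.1) for $(q^\flat,c)$. Then $L_{q^\flat,c}\,\x-e$ has frequencies comparable to $\Lambda$. So for every real $s$,
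$$\|\x\|_s\le C_s\Lambda^{1/2}\|e\|_s,\qquad \|L_{q^\flat,c}\,\x-e\|_s\le C_s\Lambda^{-1/2}\|e\|_s.$$
Since $\|q-q^\flat\|_{s_0-2}\le C\Lambda^{-2}$, Proposition (2.3.1) gives
$$\|(L_{q,c}-L_{q^\flat,c})\x\|_s\le C_s\big(\Lambda^{-2}\|\x\|_{s+1}+\|q\|_{s+1}\|\x\|_{s_0-2}\big).$$
Also $|d\Phi_q\phi|\le C\|\x\|_{s_0-2}$. Hence, for $s\ge s_0$,
$$\|\hat L_{q,c}\,\x-(e,0)\|_s\le C_s\Lambda^{-1/2}\big(\|e\|_s+\|q\|_{s+1}\|e\|_{s_0}\big).\leqno(3.2.2)$$
At the base point, $q_0-q_0^\flat=O(\Lambda^{-\infty})$ in every norm and $d\Phi_{q_0}$ is smooth. There the left side of (3.2.2) is at most $C_s\Lambda^{-1/2}\|e\|_s$ for every real $s$.

\medskip\noindent{\it The range at the base point is dense for $\|\cdot\|_{s_0}$.} Let $(w,\omega)$ be a functional, continuous for some $\|\cdot\|_s$, which annihilates the range. By the last remark $|w(e)|\le C\|e\|_{s-1/2}$ on each dyadic block, so $w$ is continuous for $\|\cdot\|_{s-1/2}$. Iterating, we find that $w=(w_0,\dots,w_k)$ consists of smooth even densities on $Y_{q_0}$.

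Testing with $u=u_k$ shows that $w_k$ is invariant under the geodesic flow. By (0.1)(i) it is a multiple of Liouville measure. Testing with $\dot c_k$ then gives $w_k=0$. In the same way $w_{k-1},\dots,w_1$ vanish in turn, and $w_0$ is a multiple of Liouville measure. Testing with $\phi$ now gives a linear relation between the differential of the area and $d\Phi_{q_0}$. So $w_0=0$ and $\omega=0$.

\medskip\noindent{\it Neumann series.} Fix a large $\Lambda_0$. On the blocks $\Pi_\Lambda e$ with $\Lambda>\Lambda_0$, use the construction above. The remaining blocks, with the factor $\R^d$, span a finite dimensional space. On it, use a fixed linear map with smooth values which inverts $\hat L_{q_0,c^0}$ up to a small error in $\|\cdot\|_{s_0}$. This defines an operator ${\cal E}_0$ with $\|{\cal E}_0\hat e\|_{s-1}\le C_s\|\hat e\|_s$.

Put $Z=1-\hat L_{q,c}\,{\cal E}_0$. If $\Lambda_0$ is large and $(q,c)$ is close to the base point, then $\|Z\hat e\|_{s_0}\le\frac12\|\hat e\|_{s_0}$. By (3.2.2) and interpolation,
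$$\|Z\hat e\|_s\le\tfrac12\|\hat e\|_s+C_s\|q\|_{s+1}\|\hat e\|_{s_0}.$$
It follows that $\|Z^n\hat e\|_s\le2^{-n}(\|\hat e\|_s+2nC_s\|q\|_{s+1}\|\hat e\|_{s_0})$. Take ${\cal E}={\cal E}_0\sum_{n\geq0} Z^n$.\qed

\section{Proof of the Main Lemma}

The {\it size} of a path in ${\cal S}_k^-$ is $\sup_t\|u(t)\|_{2k+4}$. Let $k_0\ge40$ be an absolute constant such that (3.1.1) holds for $k\geq k_0$.

\head{(4.1) Main Lemma}{\it Let $k\ge k_0$, let $q_0$ be $k$-regular, let $c^0\in\R^k$, and let $\Phi$ be admissible at $q_0$. Suppose that $P\in{\cal S}_k^+$ and $y\in\R^d$, and that
$$\delta=\|P-Q(q_0,c^0)\|_{3k-4}+|y-\Phi(q_0)|$$
is small enough. Then some path carries $P$ to a symbol $Q(q,c)$ with $q$ smooth and $\Phi(q)=y$. As $\delta\to0$, the size of the path and $\|q-q_0\|_{s_0}$ tend to $0$. If in addition $P\to Q(q_0,c^0)$ in $C^\infty$, then $q\to q_0$ in $C^\infty$.}

\pf Start from $(q_0,c^0)$ and $P_0=P$. At step $n$ put
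$$Q_n=Q(q_n,c^n),\qquad e_n=P_n-Q_n,\qquad \hat e_n=(e_n,\,y-\Phi(q_n)),$$
$$\epsilon_n=\|\hat e_n\|_{s_0},\qquad A_n(s)=1+\|q_n\|_s+\|P_n\|_s.$$
We may assume that $\epsilon_0>0$. Let $\theta_0=\log(1/\epsilon_0)$ and $\theta_{n+1}=\theta_n^{3/2}$. Let $\x_n=(\phi_n,\dot c^n,u_n)$ be the truncation of ${\cal E}\hat e_n$ to frequencies at most $\theta_n$, where ${\cal E}$ is taken at $(q_n,c^n)$. Define
$$q_{n+1}=q_n+\phi_n,\qquad c^{n+1}=c^n+\dot c^n,\qquad P_{n+1}=e^{-\ad u_n}P_n.$$

We prove by induction that $\epsilon_n\le\theta_n^{-14}$ and that $(q_n,c^n)$ stays near $(q_0,c^0)$ in $\|\cdot\|_{s_0+2}$. By (3.2.1), for $s\ge s_0+3$,
$$\|\x_n\|_{s_0+2}\le C\theta_n^3\epsilon_n,\qquad \|{\cal E}\hat e_n\|_{s-2}\le C_sA_n(s),\qquad \|\x_n\|_{s+1}\le C_s\theta_n^3A_n(s).$$
The first bound keeps the iterates near the base point when $\theta_0$ is large. The third, with (2.3.1)(b), gives $A_{n+1}(s)\le C_s\theta_n^3A_n(s)$. Since $\prod_{i<n}\theta_i^3\le\theta_n^6$, we get
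$$A_n(s)\le C_s\theta_n^7A_0(s).\leqno(4.2)$$

The new error is
$$e_{n+1}=(e_n-L_{q_n,c^n}\x_n)+(e^{-\ad u_n}-1)e_n+(e^{-\ad u_n}-1+\ad u_n)Q_n-Q(\phi_n).$$
We estimate its terms in $\|\cdot\|_{s_0}$, using (2.3.1) and Taylor's formula. The first comes from the truncation, and is at most $C_s\theta_n^{s_0+3-s}A_n(s)$. The second is at most $C\|u_n\|_{s_0+1}\|e_n\|_{s_0+1}$, where
$$\|e_n\|_{s_0+1}\le C\theta_n\epsilon_n+C_s\theta_n^{s_0+1-s}A_n(s).$$
The last two are at most $C\|\x_n\|_{s_0+2}^2$. The error in $\Phi$ is likewise a truncation term plus a quadratic term. With (4.2) this gives
$$\epsilon_{n+1}\le C\theta_n^6\epsilon_n^2+C_s\theta_n^{s_0+10-s}A_0(s).\leqno(4.3)$$
Take $s=s_0+32=2k+36$. This is at most $3k-4$, so $A_0(s)$ is bounded. Then $\epsilon_{n+1}\le C\theta_n^{-22}\le\theta_{n+1}^{-14}$ for small $\delta$, and the induction closes.

Suppose next that $\epsilon_n=O(\theta_n^{-a})$ for some $a\ge14$. Taking $s$ large in (4.3) gives the same with $4a/3-4$ in place of $a$. Repeating this, we obtain $\epsilon_n\le C_a\theta_n^{-a}$ for every $a$. Here $C_a$ depends only on a bound for one of the numbers $A_0(s)$; for $n=0$ this holds by the choice of $\theta_0$. Since $\|\x_n\|_s\le C_s\theta_n^{s-s_0+1}\epsilon_n$, the sequences $q_n$, $c^n$ and $P_n$ converge in $C^\infty$, and $\hat e_n\to0$. If $P$ stays bounded in $C^\infty$ as $\delta\to0$, then $\sum_n\|\x_n\|_s\to0$ for every $s$.

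Finally, multiply $-u_n$ by a bump function of integral one on an interval of length $2^{-n-1}$, and concatenate. Since $2^n\|u_n\|_s\to0$ for all $s$, the result is a path. It carries $P$ to $\lim Q_n$, and its size is at most $C\sup_n2^n\theta_n^{-11}$.\qed

\section{Proof of the Final Lemma}

Let ${\cal U}\subset{\cal K}$ be a $C^r$ ball, with $r\geq4$, on which $\Phi$ is everywhere admissible. Let $k\ge\max(k_0,r)$. For $q,q'\in{\cal U}$ we write $q\sim_kq'$ if $Q(q)$ and $Q(q')$ are conjugate to order $k$ and $\Phi(q)=\Phi(q')$. This is an equivalence relation.

\head{(5.1) Final Lemma}{\it Suppose that $q\sim_kq'$ and that $q'$ is $(k+1)$-regular. Then there is a $q''$, arbitrarily $C^{2k}$-close to $q'$, with $q\sim_{k+1}q''$. The new path is the old one, followed by a path whose only non-zero component has index $k+1$, followed by a path of arbitrarily small size.}

\pf Regard the old path as a path in ${\cal S}_{k+1}^-$. It carries $Q(q)$ to $Q(q')+a$, where $a$ is homogeneous of degree $-2k$. Choose $c$ so that $a'=a-c|\xi|^{-2k}$ has Liouville mean zero on $Y_{q'}$.

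A continuous functional on $H^{-3}(Y_{q'})$ which annihilates $XC^\infty$ is a first integral in $H^3\subset C^1$. By (0.1)(i) it is constant, so it annihilates $a'$. By the Hahn--Banach theorem, $a'$ is an $H^{-3}$ limit of functions $Xu$ with $u$ smooth. Since $a'$ is even, we may take $u$ odd.

Extend $u$ to be homogeneous of degree $-1-2k$. A path made of multiples of $u$ simply adds a multiple of $Xu$ to the last component. So such a path carries $Q(q')+a$ to $Q(q',c^0)+a''$, where $c^0=(0,\dots,0,c)$ is fixed and
$$\|a''\|_{3(k+1)-4}\le C\|a''\|_{H^{-3}}$$
is as small as we please. Apply (4.1) at $(q',c^0)$, with $k+1$ in place of $k$ and $y=\Phi(q)$. The constants in the resulting symbol vanish by (2.2.3).\qed

We need two further consequences of the Main Lemma.

\head{(5.2) Proposition}{\it Suppose that $q\sim_kq'$ and that $q'$ is $k$-regular.

\noindent (a) If $\tilde q\to q$ in $C^\infty$, there are $\tilde q'\to q'$ in $C^\infty$ with $\tilde q\sim_k\tilde q'$.

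\noindent (b) There are $q''\to q'$ in $C^\infty$, not isometric to $q'$, with $q\sim_kq''$.

\noindent In both cases the new path is the old one followed by a path whose size tends to zero.}

\pf (a) The old path carries $Q(\tilde q)$ to a symbol $P$ which tends to $Q(q')$ in $C^\infty$. Apply (4.1) with $y=\Phi(\tilde q)$, and then (2.2.3).

(b) Adjoin to $\Phi$ seven linear functionals, so that the enlarged map is still admissible at $q'$. The conformal factors isometric to $q'$ form an orbit of the six dimensional conformal group, and the image of this orbit in $\R^7$ has measure zero. Apply (4.1) with $P=Q(q')$, keeping the value of $\Phi$ and giving the new functionals a nearby value outside this image. Again the constants vanish.\qed

\section{Proofs of the Theorem and the Corollary}

\head{(6.1) Proposition}{\it For generic $q\in{\cal U}$ there is a Cantor set of pairwise non-isometric $p\in{\cal U}$ such that $\Phi(p)=\Phi(q)$ and $Q(p)$ is conjugate to $Q(q)$ to order $\infty$.}

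\pf We use the Banach--Mazur game [Ke, Theorem 8.33]. Two players alternately choose a decreasing sequence of non-empty open sets. A set is residual if the second player can force the intersection into it. We play second, and denote our moves by ${\cal U}_k$ and the replies by ${\cal V}_k\subset{\cal U}_k$.

At stage $k$ we hold a metric $q_k\in{\cal V}_{k-1}$ and finitely many {\it partners} $p\sim_kq_k$, each with a chosen path. The partners are $k$-regular and pairwise non-isometric. We begin at $k=\max(k_0,r)$ with a regular metric in the opponent's first set, which is its own partner.

Choose $\delta_k\le\min(4^{-k},\delta_{k-1}/2)$ so small that the closed $C^r$ balls of radius $2\delta_k$ about the partners lie in ${\cal U}$, and that metrics in different balls are never isometric. This is possible because the partners are at positive Gromov--Hausdorff distance from each other. Our move ${\cal U}_k$ is a neighborhood of $q_k$ with closure in ${\cal V}_{k-1}$, of diameter at most $2^{-k}$ for a complete metric on $C^\infty(S^2)$. We take it so small that, for every $q\in{\cal U}_k$, Proposition (5.2)(a) moves each partner by less than $\delta_k/2$ in $C^k$, adds a path of size less than $\delta_k/2$, and preserves (0.1)(ii).

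Given ${\cal V}_k$, we proceed in three steps.

(1) Choose a regular $q\in{\cal V}_k$ and move the partners by (5.2)(a).

(2) Take the partners one at a time. Replace the chosen partner by a very close regular metric. Adjust $q$ by (5.2)(a), with the roles of the two metrics interchanged, and then adjust the other partners by (5.2)(a). These changes are arbitrarily small in $C^\infty$. So $q$ stays in ${\cal V}_k$, and the open conditions (0.1)(ii) already achieved are kept. Condition (0.1)(i) holds for all the metrics after each adjustment, since they are conjugate to a regular one. At the end every partner is $(k+1)$-regular. Let $q_{k+1}$ be the final value of $q$.

(3) Apply (5.1) to each partner. Then use (5.2)(b), at order $k+1$, to replace each partner by two non-isometric ones.

Steps (2) and (3) consist of finitely many arbitrarily small changes. So we can arrange that, over the whole stage, each partner moves by at most $\delta_k$ in $C^k$, and that the pieces added at the two ends of its path have total size at most $\delta_k$. The one exception is the piece in (5.1) whose only component has index $k+1$. This completes the strategy.

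The intersection of the ${\cal U}_k$ is the single point $q=\lim q_k$. The partners form a binary tree. Along each branch they converge in $C^\infty$ to some $p\in{\cal U}$ with $\Phi(p)=\Phi(q)$. By the choice of the $\delta_k$, these limits are pairwise non-isometric and form a Cantor set.

Fix a branch. Reparametrize the pieces added at stage $k$ so that they occupy an interval of length $2^{-k}$ at each end. For $k\geq j$, their $j$th components are then $O(2^{-k})$ in $H^{2k+4-3j}$. So each component of the infinite concatenation is continuous in time with values in $C^\infty$, and we obtain a path in ${\cal S}^-_\infty$. Passing to the limit in each finite system of transport equations shows that it carries $Q(q)$ to $Q(p)$.\qed

\head{(6.2) Proof of Theorem I} Fix $N$, and let $F$ be the map which lists the area, the first $N$ non-zero eigenvalues and the first $N$ heat coefficients. These eigenvalues are simple on an open dense subset of ${\cal K}$ [U]. There $F$ is smooth in $q\in C^r$ for large $r$, and its differentials at smooth $q$ are smooth densities. The rank of $dF$ is bounded and lower semicontinuous, so it is locally constant on an open dense set ${\cal O}_N$.

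By the rank theorem, ${\cal O}_N$ has a countable basis of $C^r$ balls ${\cal U}$, with varying $r$, on each of which the following holds. Some subfamily $\Phi$ of the components of $F$ is admissible, and $F$ is a function of $\Phi$ and the area. Remove from ${\cal O}_N$ the meager exceptional set of (6.1) for each of these balls. Let ${\cal K}^*$ be the intersection of the remaining sets over all $N$. It is residual.

Let $q\in{\cal K}^*$. Any neighborhood of $q$ contains one of the balls ${\cal U}\ni q$, and (6.1) gives a Cantor set of metrics $p\in{\cal U}$. Statement (a) is (2.2.2) with $k=\infty$.

For (b), let $R=\Delta_p-U\Delta_qU^*$. It is symmetric and smoothing, so for each $m$ we have $\pm R\le C_m(1+\Delta_p)^{-m}$. The functions $\lambda\pm C_m(1+\lambda)^{-m}$ are increasing for large $\lambda$. By the min-max principle,
$$|\lambda_n(p)-\lambda_n(q)|\le C_m(1+\lambda_n(p))^{-m}$$
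for large $n$, and Weyl's law gives (b). It also shows that $p$ and $q$ have the same area. Since $\Phi(p)=\Phi(q)$, we get $F(p)=F(q)$, which is (c).\qed

\head{(6.3) Proof of the Corollary} By (b) and Weyl's law, the series
$$\sum_n\Big(e^{it\sqrt{\lambda_n(h)}}-e^{it\sqrt{\lambda_n(g)}}\Big)$$
converges locally uniformly in $t$, together with all its derivatives.\qed

\end{document}
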